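\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A second-order Lyapunov functional for thin films]{A second-order Lyapunov functional for the thin-film equation: Zero contact angle at all times and positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the one-dimensional thin-film equation $h_t+(M(h)h_{xxx})_x=0$ for arbitrarily large data and find a Lyapunov functional which contains $h_{xx}$. For the Navier-slip mobility $M(h)=h^2+bh^3$, $b\ge0$, it yields a pointwise bound for the slope. Every non-negative initial value in $H^1$ generates a global weak solution whose slope is H\"older continuous and vanishes at the contact points at every positive time. This was previously known for almost every time. For $M(h)=h^n$ with $2.7\le n\le 2.9$ the functional shows that positive films never rupture, whereas the classical positivity theorem requires $n\ge 7/2$. The proof completes squares separately on the sets where an intrinsic slope increases and where it decreases.
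\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Aim of the paper}
We consider the thin-film equation
\begin{equation}\label{eq:TFE}
h_t+\bigl(M(h)h_{xxx}\bigr)_x=0,\qquad t>0,\ x\in\T=\R/L\mathbb Z,
\end{equation}
for the height $h\ge0$ of a viscous film driven by surface tension. Even solutions of \eqref{eq:TFE} solve the problem on $(0,L/2)$ with the boundary conditions $h_x=h_{xxx}=0$, and all our constructions preserve evenness.

Two basic questions about \eqref{eq:TFE} are how regular a film is where it is very thin, and whether a positive film can reach the substrate in finite time. There is no comparison principle. For large data, the known answers rest on dissipated integrals of $h$ and $h_x$, and these give no pointwise control of the slope. We go one derivative further and show that, for suitable $k,q$ and $\lambda$, the functional
\begin{equation}\label{eq:E_intro}
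E(h)=\int_\T h^{k}\Bigl(\frac12\bigl(hh_{xx}-qh_x^2\bigr)^2+\frac\lambda3\,h_x^4\Bigr)dx
\end{equation}
is dissipated. This has two consequences.

The first one, Theorem \ref{thm:navier}, concerns the Navier-slip mobility $M(h)=h^2+bh^3$ with $b\geq0$. For every non-negative $h_0\in H^1(\T)$ we construct a global weak solution which satisfies the energy and entropy inequalities and, in addition,
\[
h(t)\in C^{1,1/29}(\T)\qquad\text{and}\qquad |h_x(t,x)|\le C\bigl(1+t^{-1}\bigr)^{1/3}h(t,x)^{1/30}\qquad\text{for \emph{all} } t>0,\ x\in\T .
\]
Thus the contact angle is zero at every positive time, including the times at which droplets merge or dry spots close. Nothing is assumed about the shape of the support. The same bounds hold for every positive classical solution throughout its lifetime, so that a Navier-slip film cannot form a corner or a cusp.

The second consequence, Theorem \ref{thm:positivity}, concerns $M(h)=h^n$ with $2.7\le n\le2.9$. For these exponents every smooth positive initial value generates a global smooth solution. It stays uniformly positive and converges exponentially to the flat film.

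The results have the following limits. We do not decide whether a Navier-slip film can touch the substrate tangentially. Our method does not cover $2.9<n<7/2$, see Remark \ref{rem:n=3}. The exponent $1/29$ is not claimed to be optimal; the travelling waves $h\sim x_+^{3/2}$ suggest $1/2$. Finally, uniqueness of weak solutions is not known, and Theorem \ref{thm:navier} does not assert that every weak solution with zero contact angle at almost every time has the above regularity.

\subsection*{Navier slip and two-phase thin films}
Our starting point is the work of \textsc{Assenmacher}, \textsc{Bruell} and \textsc{Lienstromberg} \cite{ABL} on an Ellis film of thickness $g$ which lies on a Newtonian film of thickness $f$; see \cite{EMM} for two Newtonian fluids. They construct strong solutions for short times, and leave open what happens when a layer becomes thin. In their notation, the fluxes $J_f$ and $J_g$ of the two layers are related by
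\[
J_g=\frac{3g}{2f}J_f+\Bigl(\frac{ms^+}{4}fg^2+\frac{s^+}{3\mu_0^+}g^3\Bigr)(f+g)_{xxx}+C_pg^{p+2}|(f+g)_{xxx}|^{p-1}(f+g)_{xxx}.
\]
Although no fluid slips on the wall, the lower layer therefore acts on the upper one like a Navier-slip condition. If the lower layer is flat and carries no net flux, and if the stresses stay on the Newtonian plateau of the Ellis law, then $g$ solves \eqref{eq:TFE} with $M(g)=g^2+bg^3$ after a rescaling of time. This is the degeneracy we analyse. The reduction is only a motivation, and we prove nothing about the coupled system.

\subsection*{Related results}
Non-negative weak solutions of \eqref{eq:TFE} with $M(h)=h^n$ were constructed by \textsc{Bernis} and \textsc{Friedman} \cite{BF}. They are H\"older continuous in space with exponent $1/2$. For $n<3$, \textsc{Beretta}, \textsc{Bertsch} and \textsc{Dal Passo} \cite{BBD} and \textsc{Bertozzi} and \textsc{Pugh} \cite{BP} obtained solutions which belong to $C^1$ for almost every time. Regularity at the contact line on whole time intervals is known near special solutions such as travelling waves, see \cite{GGKO,GW}. The recent uniqueness theorem of \textsc{Taranets} and \textsc{Chugunova} \cite{TC} assumes a prescribed structure of the solution near its zeros. For the porous-medium equation, a pointwise gradient estimate for arbitrary data goes back to \textsc{Aronson} \cite{Ar}, who used the maximum principle. We are not aware of an earlier estimate of this kind for \eqref{eq:TFE}.

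Positive solutions stay positive if $n\ge4$ \cite{BF} and, more generally, if $n\ge7/2$ \cite{BBDK,BBD,BP}. In the opposite direction, \textsc{Hilder} and \textsc{Jansen} \cite{HJ} recently proved finite-time rupture for $0<n<1$, and formal asymptotics predict rupture for $n<2$; see the discussion in \cite{HJ}. The last step of our positivity proof, which combines a modulus of continuity with the entropy $\int h^{3/2-n}$, is that of \cite{BF,BBDK}. The improvement comes from a better modulus.

Closest in method are the weighted energies $\int h^{-p}h_x^2$ of \textsc{Laugesen} \cite{La} and the systematic integration by parts of \textsc{J\"ungel} and \textsc{Matthes} \cite{JM}. From them we take the idea of adding exact derivatives until the dissipation becomes a sum of squares. For the second-order functional \eqref{eq:E_intro} we use piecewise polynomial fluxes instead of polynomial ones. The usual regularisation of the mobility passes through exponents for which we have no dissipation, so we regularise by a singular source term instead.

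\subsection*{Outline of the paper}
Section \ref{sec:functional} introduces variables in which the dissipation of $E$ is a polynomial with constant coefficients. Its sign is determined in Section \ref{sec:dissipation}. Section \ref{sec:navier} treats existence and regularity for Navier slip, and Section \ref{sec:positivity} treats positivity and long-time behaviour. The completion of squares and two standard lemmas are placed in the appendix. Finite decimals are exact unless stated otherwise.

\section{The functional}\label{sec:functional}

\subsection{Intrinsic variables}
Given numbers $n,q$ and $\lambda>0$, we put
\[
\eps=n-3+3q,\qquad \nu=1-q-\eps,\qquad \vartheta=1+\eps .
\]
We use two choices of the parameters:
\begin{align}
&n=2, && q=0.3, && \lambda=0.9, && \text{so that } \eps=-0.1,\ \nu=0.8,\ \vartheta=0.9;\tag{A}\label{A}\\
&2.7\le n\le 2.9, && q=1-\tfrac n3\in\bigl[\tfrac1{30},\tfrac1{10}\bigr], && \lambda=1.35, && \text{so that } \eps=0,\ \nu=1-q,\ \vartheta=1.\tag{B}\label{B}
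\end{align}
Let $h\in C^\infty(\T)$ be positive. We introduce a coordinate $\psi$ by $d\psi=h^{q-1}dx$ and denote the derivative with respect to $\psi$ by a prime, so that $u'=h^{1-q}u_x$. Functions on $\T$ are periodic in $\psi$, and all integrals extend over one period. The intrinsic slope and its derivatives are
\[
S=h^{-q}h_x=(\log h)',\qquad S_1=S',\qquad S_2=S'',\qquad S_3=S'''.
\]
In case \eqref{B}, $S$ is constant on the travelling wave $x^{3/n}$. Using $h'=Sh$ we find $h_{xx}=h^{2q-1}(S_1+qS^2)$ and
\begin{equation}\label{eq:omega}
h^{n-1}h_{xxx}=h^{\eps}\omega,\qquad \omega=S_2+(4q-1)SS_1+q(2q-1)S^3 .
\end{equation}
We define
\begin{equation}\label{eq:E}
E(h)=\int F\,h^{-\eps}dx=\int F\,h^\nu d\psi,\qquad F=\frac12S_1^2+\frac\lambda3S^4 .
\end{equation}
This is \eqref{eq:E_intro} with $k=-\eps-4q$. The functional controls the slope pointwise.

\begin{lemma}[Slope bound]\label{lem:slope}
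For every positive $h\in C^\infty(\T)$ we have $h^{\nu-3q}|h_x|^3\le CE(h)$ on $\T$, with an absolute constant $C$. In case \eqref{A} it follows that
\begin{equation}\label{eq:slope}
|h_x|\le CE(h)^{1/3}h^{1/30},\qquad |h_x(x)-h_x(y)|\le CE(h)^{10/29}|x-y|^{1/29}.
\end{equation}
\end{lemma}

\begin{proof}
The function $h^\nu S^3=h^{\nu-3q}h_x^3$ has a zero, and
$|(h^\nu S^3)'|\le h^\nu(3S^2|S_1|+\nu S^4)\le CFh^\nu$. Integration gives the first claim.

In case \eqref{A} we have $\nu-3q=-0.1$, which proves the first estimate in \eqref{eq:slope}. Moreover, \eqref{eq:E_intro} with $k=-1.1$ shows that $\int h^{9/10}h_{xx}^2\,dx\le CE$. Hence $\Phi=|h_x|^{27/2}h_x$ satisfies
\[
\int\Phi_x^2\,dx=C\int|h_x|^{27}h_{xx}^2\,dx\le CE^9\int h^{9/10}h_{xx}^2\,dx\le CE^{10}.
\]
Therefore $|h_x(x)-h_x(y)|^{29/2}\le C|\Phi(x)-\Phi(y)|\le CE^5|x-y|^{1/2}$.
\end{proof}

\subsection{Variation along a flow}
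We write $dE(h)[\eta]=\frac{d}{ds}E(h+s\eta)|_{s=0}$.

\begin{lemma}\label{lem:variation}
For every positive $h\in C^\infty(\T)$ and every $V\in C^\infty(\T)$,
\[
dE(h)\bigl[-(hV)_x\bigr]=-\int Y\,h^{-\eps}V'\,d\psi,
\]
where
\begin{equation}\label{eq:Y}
Y=S_3+(\nu-\vartheta)SS_2+\bigl(2\nu+\tfrac\vartheta2\bigr)S_1^2-(\vartheta\nu+4\lambda)S^2S_1+\vartheta\lambda S^4 .
\end{equation}
\end{lemma}

\begin{proof}
Let $h$ evolve by $h_t+(hV)_x=0$, and put $e=V_x$ and $D_t=\partial_t+V\partial_x$. Then $D_th=-eh$ and $D_t(u_x)=(D_tu)_x-eu_x$. Since $2-q=\nu+\vartheta$, this gives $D_t(u')=(D_tu)'-(\nu+\vartheta)eu'$. In particular,
\[
D_tS=-e'-(\nu+\vartheta)eS,\qquad D_tS_1=(D_tS)'-(\nu+\vartheta)eS_1 .
\]
We also have
\[
\frac{d}{dt}\int u\,h^{-\eps}dx=\int(D_tu+\vartheta eu)\,h^{-\eps}dx,\qquad
\int u'v\,h^\nu d\psi=-\int u\,(v'+\nu Sv)\,h^\nu d\psi .
\]
With $P=-S_2-\nu SS_1+\frac43\lambda S^3$, two integrations by parts yield
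\begin{align*}
\frac{dE}{dt}&=\int\Bigl(P\,D_tS-(\nu+\vartheta)eS_1^2+\vartheta eF\Bigr)h^\nu d\psi\\
&=-\int e\,\Bigl(-P'+\vartheta SP+(\nu+\vartheta)S_1^2-\vartheta F\Bigr)h^\nu d\psi .
\end{align*}
Expanding the last bracket gives $Y$. Finally, $eh^\nu=h^{-\eps}V'$.
\end{proof}

\subsection{Normal form of the dissipation}
For $M(h)=h^n$ the velocity is $V=h^\eps\omega$ by \eqref{eq:omega}. Consequently,
\begin{equation}\label{eq:XY}
dE(h)\bigl[-(h^nh_{xxx})_x\bigr]=-\int XY\,d\psi,\qquad X=\omega'+\eps S\omega .
\end{equation}
The height $h$ no longer appears in the integrand. We write
\[
X=S_3+x_1SS_2+x_2S_1^2+x_3S^2S_1+x_4S^4,\qquad Y=S_3+y_1SS_2+y_2S_1^2+y_3S^2S_1+y_4S^4 .
\]
By \eqref{eq:omega} and \eqref{eq:Y}, the coefficients are
\[
\begin{array}{lll}
\eqref{A}: & (x_i)=(0.1,\ 0.2,\ -0.38,\ 0.012), & (y_i)=(-0.1,\ 2.05,\ -4.32,\ 0.81),\\[2pt]
\eqref{B}: & (x_i)=(4q-1,\ 4q-1,\ 6q^2-3q,\ 0), & (y_i)=(-q,\ 2.5-2q,\ q-6.4,\ 1.35).
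\end{array}
\]
We assign the weight $1$ to $S$ and the weight $j+1$ to $S_j$. Then $XY$ has weight $8$. Let $\equiv$ denote equality up to the derivative of a polynomial of weight $7$. Differentiating $SS_2^2$, $S^4S_2$ and $S^7$ gives
\begin{equation}\label{eq:rules1}
SS_2S_3\equiv-\tfrac12S_1S_2^2,\qquad S^4S_3\equiv-4S^3S_1S_2,\qquad S^6S_1\equiv0 .
\end{equation}
Differentiating $S_1^2S_2$, $SS_1^3$, $S^2S_1S_2$, $S^3S_1^2$ and $S^5S_1$ gives
\begin{equation}\label{eq:rules2}
\begin{gathered}
S_1^2S_3\equiv-2S_1S_2^2,\qquad SS_1^2S_2\equiv-\tfrac13S_1^4,\qquad S^2S_1S_3\equiv-S^2S_2^2+\tfrac23S_1^4,\\
S^3S_1S_2\equiv-\tfrac32S^2S_1^3,\qquad S^5S_2\equiv-5S^4S_1^2 .
\end{gathered}
\end{equation}
Note that the five monomials behind \eqref{eq:rules2} all contain the factor $S_1$. Multiplying out, we obtain
\begin{equation}\label{eq:N}
XY\equiv N:=S_3^2-c_1S_1S_2^2+c_2S^2S_2^2+c_3S_1^4+c_4S^2S_1^3+c_5S^4S_1^2+c_6S^8,
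\end{equation}
where
\begin{align*}
c_1&=\tfrac12(x_1+y_1)+2(x_2+y_2), & c_2&=x_1y_1-(x_3+y_3),\\
c_3&=\tfrac23(x_3+y_3)-\tfrac13(x_1y_2+x_2y_1)+x_2y_2, & c_6&=x_4y_4,\\
c_4&=6(x_4+y_4)-\tfrac32(x_1y_3+x_3y_1)+x_2y_3+x_3y_2,\\
c_5&=-5(x_1y_4+x_4y_1)+x_2y_4+x_4y_2+x_3y_3 .
\end{align*}
In case \eqref{A} this means
\begin{equation}\label{eq:cA}
(c_1,\dots,c_6)=(4.5,\ 4.69,\ -2.785,\ 3.88,\ 1.4292,\ 0.00972).
\end{equation}
In case \eqref{B} we have $c_6=0$ and
\begin{equation}\label{eq:cB}
\begin{gathered}
c_1=2.5+5.5q,\qquad c_2=6.4+3q-10q^2,\qquad c_3=\tfrac13(19q-17.8),\\
c_4=4.9+5.8q+14.5q^2-3q^3,\qquad c_5=5.4-2.4q-41.4q^2+6q^3 .
\end{gathered}
\end{equation}

\section{Dissipation of the functional}\label{sec:dissipation}

The term $S_1S_2^2$ in \eqref{eq:N} changes sign with $S_1$. However, the rules \eqref{eq:rules2} can be applied independently on $\{S_1>0\}$ and on $\{S_1<0\}$, because they produce no boundary terms where $S_1$ vanishes. We may therefore use a different sum of squares on each of these sets. We abbreviate
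\[
\rho=S_3^2+|S_2|^{8/3}+S_1^4+S^8,\qquad \Dcal=\int\rho\,d\psi .
\]
Every monomial of weight $7$ in $S,\dots,S_3$ is bounded in modulus by $\rho^{7/8}$.

\begin{proposition}\label{prop:key}
Let $S$ be a smooth periodic function of $\psi$.
\begin{enumerate}
\item[(a)] In case \eqref{A} there are a periodic Lipschitz function $\Sigma$ and a function $R\ge0$ such that
\[
XY=R+\Sigma'\quad\text{a.e.},\qquad |\Sigma|\le C\rho^{7/8},\qquad \int R\,d\psi\ge c\,\Dcal ,
\]
with absolute constants $c,C>0$.
\item[(b)] In case \eqref{B} we have $\int XY\,d\psi\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textsc{Gluing.} Consider first case \eqref{A}, or case \eqref{B} with $q\in\{\frac1{30},\frac1{10}\}$. By \eqref{eq:N} and Lemma \ref{lem:squares} there are polynomial identities
\[
XY=R^\pm+\bigl(\Sigma_0+S_1T^\pm\bigr)',\qquad\text{with } R^\pm\ge0\ \text{ whenever }\pm S_1\ge0 .
\]
Here $\Sigma_0$ has weight $7$ and is the same for both signs, and $T^\pm$ have weight $5$. We put
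\[
\Sigma=\Sigma_0+\max(S_1,0)\,T^++\min(S_1,0)\,T^-,\qquad
R=\begin{cases}R^+&\text{if }S_1\ge0,\\ R^-&\text{if }S_1<0.\end{cases}
\]
Then $\Sigma$ is Lipschitz and periodic, $|\Sigma|\le C\rho^{7/8}$ and $R\ge0$. The identity $XY=R+\Sigma'$ is clear where $S_1\neq0$. It also holds almost everywhere on $\{S_1=0\}$, because there $S_1$, $\max(S_1,0)$ and $\min(S_1,0)$ have vanishing derivative almost everywhere. In particular, $\int XY\,d\psi\ge0$.

\medskip\noindent\textsc{Coercivity in case \eqref{A}.} Here Lemma \ref{lem:squares} gives $R\ge c(S_3^2+S_1^4+S^8)$. Moreover,
\[
\int|S_2|^{8/3}d\psi=-\frac53\int S_1|S_2|^{2/3}S_3\,d\psi\le\frac53\Bigl(\int S_1^4\,d\psi\Bigr)^{1/4}\Bigl(\int|S_2|^{8/3}d\psi\Bigr)^{1/4}\Bigl(\int S_3^2\,d\psi\Bigr)^{1/2}.
\]
Hence $\int|S_2|^{8/3}d\psi\le C\int(S_3^2+S_1^4)\,d\psi$, and (a) follows.

\medskip\noindent\textsc{Intermediate exponents in case \eqref{B}.} We keep $S$ fixed and regard $I(q)=\int N\,d\psi$ as a function of $q$. By \eqref{eq:cB},
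\[
\frac{d^2I}{dq^2}=-20\int S^2S_2^2\,d\psi+(29-18q)\int S^2S_1^3\,d\psi-(82.8-36q)\int S^4S_1^2\,d\psi .
\]
By \eqref{eq:rules2},
\[
\Bigl|\int S^2S_1^3\,d\psi\Bigr|=\frac23\Bigl|\int S^3S_1S_2\,d\psi\Bigr|\le\frac13\int\bigl(S^2S_2^2+S^4S_1^2\bigr)d\psi .
\]
Thus $I$ is concave on $[\frac1{30},\frac1{10}]$. It is non-negative at both endpoints, and (b) follows.
\end{proof}

The coercivity in case \eqref{A} allows us to include the cubic part of the Navier-slip mobility. We also include the source term which will serve as a regularisation.

\begin{proposition}\label{prop:ODE}
Let $E$ be given by case \eqref{A}, and let $M(h)=h^2+bh^3$ with $b\ge0$. For every $B>0$ there are $c,C>0$, depending only on $b$, $B$ and $L$, such that
\[
dE(h)\Bigl[-\bigl(M(h)h_{xxx}\bigr)_x+\frac\delta h\Bigr]\le-c\,E(h)^2+C
\]
for all $\delta\ge0$ and all positive $h\in C^\infty(\T)$ with $\|h\|_{H^1}\le B$.
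\end{proposition}

\begin{proof}
\textsc{The flux term.} The velocity is $V=(1+bh)h^\eps\omega$, so that $h^{-\eps}V'=(1+bh)X+bW\omega$ with $W=hS=h'$. Lemma \ref{lem:variation} and Proposition \ref{prop:key}(a) give
\begin{align*}
dE(h)\bigl[-(M(h)h_{xxx})_x\bigr]&=-\int(1+bh)R\,d\psi-b\int W(\omega Y-\Sigma)\,d\psi\\
&\le-c\,\Dcal+Cb\Bigl(\int W^8d\psi\Bigr)^{1/8}\Dcal^{7/8}.
\end{align*}
Since $h\le C$ and $W'=h(S_1+S^2)$, we have
\[
\int W^2d\psi=\int h^{7/10}h_x^2\,dx\le C,\qquad \int (W')^4d\psi\le C\Dcal .
\]
The function $W$ has a zero. Hence
\[
\|W\|_\infty^{5/2}\le\frac52\int|W|^{3/2}|W'|\,d\psi\le\frac52\Bigl(\int W^2d\psi\Bigr)^{3/4}\Bigl(\int (W')^4d\psi\Bigr)^{1/4}\le C\Dcal^{1/4},
\]
and $\int W^8d\psi\le C\|W\|_\infty^6\le C\Dcal^{3/5}$. The error term is thus bounded by $Cb\,\Dcal^{19/20}$, and the contribution of the flux is at most $-\frac c2\Dcal+C$. By the Cauchy--Schwarz inequality,
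\begin{equation}\label{eq:E_D}
E^2\le\int F^2d\psi\int h^{2\nu}d\psi\le C\Dcal\int h^{9/10}dx\le C\Dcal .
\end{equation}

\medskip\noindent\textsc{The source term.} It remains to show that $dE(h)[1/h]\le0$. If $h_t=1/h$, then
\[
S_t=(h^{-q}h_t)_x=-1.3\,h^{-2}S,\qquad (S_1)_t=0.7\,h^{-2}S_1+(S_t)'=h^{-2}\bigl(-0.6\,S_1+2.6\,S^2\bigr),
\]
and $(h^{-\eps})_t=0.1\,h^{-2}h^{-\eps}$. With $F=0.5\,S_1^2+0.3\,S^4$ we obtain
\[
dE(h)[1/h]=\int h^{-1.2}\bigl(-0.55\,S_1^2+2.6\,S^2S_1-1.53\,S^4\bigr)d\psi .
\]
Since $\int h^{-1.2}S^2S_1\,d\psi=0.4\int h^{-1.2}S^4d\psi$, this equals $-\int h^{-1.2}(0.55\,S_1^2+0.49\,S^4)\,d\psi\le0$.
\end{proof}

\section{Existence and regularity for Navier slip}\label{sec:navier}

In this section $M(h)=h^2+bh^3$ with $b\ge0$, and $E$ is given by case \eqref{A}. For $0\le a<1$ we define the entropy $G_a\geq0$ by
\[
G_a''(s)=\frac{s^a}{M(s)},\qquad G_a(1)=G_a'(1)=0 .
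\]
If $a>0$, then $G_a$ extends continuously to $s=0$.

\begin{theorem}[Zero contact angle at all times]\label{thm:navier}
Let $h_0\in H^1(\T)$ be non-negative. There is a non-negative function $h\in C([0,\infty)\times\T)\cap L_\infty(0,\infty;H^1(\T))$ with $h(0)=h_0$ and the following properties.
\begin{enumerate}
\item[(i)] Let $\mathcal P=\{(t,x);\ t>0,\ h(t,x)>0\}$ and $\mathcal P_t=\mathcal P\cap((0,t)\times\T)$. Then $h_{xx},h_{xxx}\in L_{2,\mathrm{loc}}(\mathcal P)$, and
\[
\int_0^\infty\!\!\int_\T h\varphi_t+\iint_{\mathcal P}M(h)h_{xxx}\varphi_x=0\qquad\text{for all }\varphi\in C_c^\infty((0,\infty)\times\T).
\]
The mass is conserved, and for all $t>0$ and $a\in(0,1)$,
\begin{gather*}
\frac12\int h_x(t)^2\,dx+\iint_{\mathcal P_t}M(h)h_{xxx}^2\le\frac12\int h_{0,x}^2\,dx,\\
\int G_a(h(t))\,dx+\iint_{\mathcal P_t}\Bigl(h^ah_{xx}^2+\frac{a(1-a)}3h^{a-2}h_x^4\Bigr)\le\int G_a(h_0)\,dx .
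\end{gather*}
\item[(ii)] The slope $h_x$ is continuous on $(0,\infty)\times\T$. For all $t>0$ and $x,y\in\T$,
\begin{equation}\label{eq:main}
\begin{aligned}
|h_x(t,x)|&\le C(1+t^{-1})^{1/3}\,h(t,x)^{1/30},\\
|h_x(t,x)-h_x(t,y)|&\le C(1+t^{-1})^{10/29}\,|x-y|^{1/29},
\end{aligned}
\end{equation}
where $C$ depends only on $b$, $L$ and an upper bound for $\|h_0\|_{H^1}$. In particular, $h_x(t,x)=0$ whenever $t>0$ and $h(t,x)=0$.
\end{enumerate}
Moreover, every smooth positive solution of \eqref{eq:TFE} satisfies \eqref{eq:main} on its maximal interval of existence $[0,T)$. If $T<\infty$, then $h(t)$ converges in $C^1(\T)$ as $t\nearrow T$. The limit has at least one zero, and $h(T,x)\le C_T|x-x_0|^{30/29}$ for each of its zeros $x_0$.
\end{theorem}

\begin{proof}
For $0<\delta\le\frac12$ we consider the regularised problem
\begin{equation}\label{eq:reg}
h_t+\bigl(M(h)h_{xxx}\bigr)_x=\frac\delta h,\qquad h(0)=h_0^\delta:=\eta_\delta*h_0+\delta,
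\end{equation}
where $\eta_\delta\ge0$ is an even mollifier. By Lemma \ref{lem:continuation} it has a smooth positive solution $h=h^\delta$ on a maximal interval $[0,T_\delta)$. If $G$ is smooth on $(0,\infty)$ and $w=G''M$, then integration by parts gives the standard identity
\begin{equation}\label{eq:entropy}
\frac d{dt}\int G(h)\,dx=-\int w(h)h_{xx}^2\,dx+\frac13\int w''(h)h_x^4\,dx+\delta\int\frac{G'(h)}h\,dx .
\end{equation}
In \eqref{eq:entropy}, and for the entropies below, primes denote derivatives with respect to $h$.

\medskip\noindent\textsc{Uniform bounds.} Let $t<T_\delta$ and $t\le\delta^{-1/2}$. Testing \eqref{eq:reg} with $-h_{xx}$ yields
\begin{equation}\label{eq:energy}
\frac12\int h_x(t)^2\,dx+\int_0^t\!\!\int\Bigl(M(h)h_{xxx}^2+\delta\,\frac{h_x^2}{h^2}\Bigr)=\frac12\int(h_{0,x}^\delta)^2\,dx\le\frac12\int h_{0,x}^2\,dx .
\end{equation}
We have $G_0'(s)\le1$ for $s\ge1$ and $G_0'(s)\le-(s^{-1}-1)/(1+b)$ for $s\le1$. Hence $G_0'(s)/s\le C-cs^{-2}$ for all $s>0$. Furthermore, $G_0(s)\le s-1-\log s$, so that $\int G_0(h_0^\delta)\,dx\le C|\log\delta|$. Identity \eqref{eq:entropy} with $w=1$ gives $\delta\int_0^t\!\int h^{-2}\le C|\log\delta|$. Consequently,
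\begin{equation}\label{eq:source}
\int_0^t\!\!\int\Bigl(\frac\delta h\Bigr)^2\le C\delta|\log\delta|,\qquad \int_0^t\!\!\int\frac\delta h\le C\delta^{1/4}|\log\delta|^{1/2}.
\end{equation}
The second estimate bounds the mass. Together with \eqref{eq:energy} it gives $\|h(t)\|_{H^1}\le B$, with $B$ independent of $\delta$ and $t$. By Proposition \ref{prop:ODE} we have $\frac d{dt}E\le-cE^2+C$, and comparison with this differential inequality shows that
\begin{equation}\label{eq:E_bound}
E(h(t))\le C(1+t^{-1}),\qquad E(h(t))\le\max\bigl\{E(h_0^\delta),C\bigr\}.
\end{equation}

\medskip\noindent\textsc{Positivity of the approximations.} We claim that $T_\delta>\delta^{-1/2}$. Suppose otherwise. The second estimate in \eqref{eq:E_bound} and Lemma \ref{lem:slope} give $|h_x|\le A_\delta h^{1/30}$ on $[0,T_\delta)$. We apply \eqref{eq:entropy} with $G(s)=1/s$, for which $w(s)=2/s+2b$, and find
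\[
\frac d{dt}\int\frac{dx}h\le\int\Bigl(\frac43A_\delta^4\,h^{2/15}-\delta\Bigr)h^{-3}dx\le C_\delta .
\]
The last step uses that the integrand is a function of $h\in(0,\infty)$ which is bounded from above. Thus $\int h^{-1}dx$ and $\|h\|_{W^1_\infty}$ stay bounded on $[0,T_\delta)$. By Lemma \ref{lem:lower}, $h$ is bounded away from zero. This contradicts Lemma \ref{lem:continuation}.

\medskip\noindent\textsc{Passage to the limit.} Fix $T>0$. For small $\delta$, the functions $h^\delta$ are bounded in $L_\infty(0,T;H^1)$. By \eqref{eq:energy} and \eqref{eq:source}, their time derivatives are bounded in $L_2(0,T;H^{-1})$. By \cite[Corollary 4]{Si} they are therefore relatively compact in $C([0,T]\times\T)$. Along a diagonal sequence, $h^\delta\to h$ locally uniformly on $[0,\infty)\times\T$, with $h\ge0$, $h(0)=h_0$ and $\|h(t)\|_{H^1}\le B$.

By \eqref{eq:E_bound} and Lemma \ref{lem:slope}, the functions $h^\delta$ satisfy \eqref{eq:main} for $t\le\delta^{-1/2}$, with $C$ independent of $\delta$. By interpolation between $C(\T)$ and $C^{1,1/29}(\T)$, it follows that $h^\delta_x\to h_x$ locally uniformly on $(0,\infty)\times\T$. This proves (ii).

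For $a\in(0,1)$ the function $G_a'(s)/s$ is bounded from above. Hence \eqref{eq:entropy} with $w(s)=s^a$ shows that $h^\delta$ satisfies the entropy inequality in (i), with $h_0^\delta$ in place of $h_0$, up to an error $C_a\delta t$. On compact subsets of $\mathcal P$ the functions $h^\delta$ are uniformly positive for small $\delta$, so that $h^\delta_{xx}$ and $h^\delta_{xxx}$ converge weakly in $L_2$ there. Both inequalities in (i) now follow from weak lower semicontinuity and monotone convergence.

For $\sigma\in(0,1)$ and small $\delta$, estimate \eqref{eq:energy} bounds the $L_2$-norm of the flux $M(h^\delta)h^\delta_{xxx}$ on $\{h\le\sigma,\ t\le T\}$ by $C\sigma$. We may thus pass to the limit in the weak form of \eqref{eq:reg}, letting first $\delta\to0$ and then $\sigma\to0$. By \eqref{eq:source} the source term disappears and the mass is conserved.

\medskip\noindent\textsc{Classical solutions.} A smooth positive solution of \eqref{eq:TFE} conserves mass and satisfies \eqref{eq:energy} with $\delta=0$. So Proposition \ref{prop:ODE} and Lemma \ref{lem:slope} give \eqref{eq:main} directly. If $T<\infty$, then $h_t\in L_2(0,T;H^{-1})$. Hence $h(t)$ converges in $H^{-1}$ as $t\nearrow T$, and by \eqref{eq:main} also in $C^1$. The limit has a zero by Lemma \ref{lem:continuation}. Since $h(T)^{29/30}$ is Lipschitz by \eqref{eq:main}, the last assertion follows.
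\end{proof}

\begin{remark}
If $b=0$, then Proposition \ref{prop:ODE} holds without the additive constant, and \eqref{eq:E_D} involves only $\int h^{9/10}dx$. The solutions of Theorem \ref{thm:navier} then satisfy
\[
|h_x(t,x)|^3\le C\,L^{1/10}\,\|h_0\|_{L_1}^{9/10}\;t^{-1}\,h(t,x)^{1/10}
\]
with an absolute constant $C$. This bound depends on the initial value only through its mass.
\end{remark}

\section{Positivity and long-time behaviour}\label{sec:positivity}

We now turn to the mobility $M(h)=h^n$, and let $E$ be given by case \eqref{B}.

\begin{theorem}[No rupture]\label{thm:positivity}
Let $2.7\le n\le2.9$ and let $h_0\in C^\infty(\T)$ be positive. Then the smooth solution of $h_t+(h^nh_{xxx})_x=0$ with $h(0)=h_0$ exists for all $t\ge0$, and $E(h(t))$ is non-increasing. Moreover, there are $c,C>0$, depending on $n$ and $h_0$, such that
\[
h(t,x)\ge c,\qquad |h_x(t,x)|\le C,\qquad \Bigl\|h(t)-\frac1L\int h_0\,dx\Bigr\|_{H^1}\le Ce^{-ct}
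\]
for all $t\ge0$ and $x\in\T$.
\end{theorem}

\begin{proof}
Let $[0,T)$ be the maximal interval of existence. The constants below do not depend on $T$. Conservation of mass and the energy identity give $h\le C$.

By \eqref{eq:XY} and Proposition \ref{prop:key}(b), $E(h(t))$ is non-increasing. In case \eqref{B} we have $\nu-3q=\frac{4n}3-3$. Lemma \ref{lem:slope} therefore yields
\begin{equation}\label{eq:Lip}
\bigl|\bigl(h^{4n/9}\bigr)_x\bigr|\le CE(h_0)^{1/3}\qquad\text{on }[0,T)\times\T .
\end{equation}
Next we use \eqref{eq:entropy} with $\delta=0$, $M(s)=s^n$ and $G(s)=s^{3/2-n}$. Since $\int h^{-3/2}h_x^2h_{xx}\,dx=\frac12\int h^{-5/2}h_x^4\,dx$, we obtain
\[
\frac d{dt}\int h^{3/2-n}dx=-\Bigl(n-\frac32\Bigr)\Bigl(n-\frac12\Bigr)\int h^{-1/2}\Bigl(h_{xx}-\frac{h_x^2}{2h}\Bigr)^2dx\le0 .
\]
The condition $n\ge2.7$ is equivalent to $n-\frac32\ge\frac{4n}9$. As $h\le C$, it follows that $\int h^{-4n/9}dx\le C$. In view of \eqref{eq:Lip}, Lemma \ref{lem:lower} applies to $u=h^{4n/9}$ and gives $h\ge c$. Then \eqref{eq:Lip} bounds $h_x$, and $T=\infty$ by Lemma \ref{lem:continuation}. Finally, by Poincar\'e's inequality,
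\[
\frac d{dt}\int h_x^2\,dx=-2\int h^nh_{xxx}^2\,dx\le-2c^n\Bigl(\frac{2\pi}L\Bigr)^4\int h_x^2\,dx ,
\]
which implies the exponential convergence.
\end{proof}

\begin{remark}\label{rem:n=3}
The argument does not extend to $n=3$, $q=0$, for any value of $\lambda$. In this case $(c_1,\dots,c_6)=(\frac52,\,1+4\lambda,\,-\frac73-\frac83\lambda,\,4\lambda-\frac12,\,4\lambda,\,0)$, and $S=A\tanh\psi$ gives
\[
\int_\R N\,d\psi=\frac{4A^2}{105}\Bigl(80-40A-(44+16\lambda)A^2+(16\lambda-2)A^3+12\lambda A^4\Bigr).
\]
The bracket vanishes at $A=-2$ and changes sign there unless $\lambda=\frac78$. For $\lambda=\frac78$ it is negative at $A=\frac32$. Hence $N$ has no representation as in Lemma \ref{lem:squares}.
\end{remark}

\appendix
\section{Auxiliary results}

\begin{lemma}[Completion of squares]\label{lem:squares}
Let $N$ be given by \eqref{eq:N}, either in case \eqref{A} or in case \eqref{B} with $q\in\{\frac1{30},\frac1{10}\}$. There are a number $\alpha$ and polynomials $R^\pm$, $T^\pm$ in $S,\dots,S_3$, of weights $8$ and $5$, such that
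\[
N=R^\pm+\bigl(-\alpha SS_2^2+S_1T^\pm\bigr)',\qquad R^\pm\ge0\ \text{ whenever }\pm S_1\ge0 .
\]
In case \eqref{A} we even have $R^\pm\ge c(S_3^2+S_1^4+S^8)$ whenever $\pm S_1\ge0$, with $c>0$.
\end{lemma}

\begin{proof}
For real numbers $\alpha,\beta,\gamma,u,w$ we put $Q=S_3+\alpha SS_2+\beta S_1^2+\gamma S^2S_1$. Then
\begin{align*}
Q^2-\alpha(SS_2^2)'&\equiv S_3^2-(\alpha+4\beta)S_1S_2^2+(\alpha^2-2\gamma)S^2S_2^2\\
&\quad+\bigl(\tfrac43\gamma-\tfrac23\alpha\beta+\beta^2\bigr)S_1^4+(2\beta-3\alpha)\gamma\,S^2S_1^3+\gamma^2S^4S_1^2,\\
S_1(S_2+uSS_1)^2&\equiv S_1S_2^2-\tfrac23u\,S_1^4+u^2S^2S_1^3,\\
S^2(S_2+wSS_1)^2&\equiv S^2S_2^2-3w\,S^2S_1^3+w^2S^4S_1^2 .
\end{align*}
Only the rules \eqref{eq:rules2} are used here, so the omitted terms are of the form $(S_1T)'$. It follows that $N=R+(-\alpha SS_2^2+S_1T)'$ with
\begin{equation}\label{eq:R}
R=Q^2+\kappa S_1(S_2+uSS_1)^2+KS^2(S_2+wSS_1)^2+r_0S_1^4+r_1S^2S_1^3+r_2S^4S_1^2+c_6S^8,
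\end{equation}
where
\begin{align*}
\kappa&=\alpha+4\beta-c_1, & r_0&=c_3-\tfrac43\gamma+\tfrac23\alpha\beta-\beta^2+\tfrac23\kappa u,\\
K&=c_2-\alpha^2+2\gamma, & r_1&=c_4+(3\alpha-2\beta)\gamma-\kappa u^2+3Kw,\\
&& r_2&=c_5-\gamma^2-Kw^2 .
\end{align*}
In case \eqref{A} the coefficients $c_i$ are given by \eqref{eq:cA}. In case \eqref{B}, formula \eqref{eq:cB} gives
\[
(c_1,\dots,c_5)=\begin{cases}(3.05,\ 6.6,\ -5.3,\ 5.622,\ 4.752)&\text{if }q=\frac1{10},\\[3pt]
\bigl(\frac{161}{60},\ \frac{292}{45},\ -\frac{103}{18},\ \frac{1916}{375},\ \frac{11867}{2250}\bigr)&\text{if }q=\frac1{30}.\end{cases}
\]
We choose the parameters as in the following table. The values of $\alpha,\beta,\gamma,u,w$ are exact, and the last five columns are rounded to four decimals.
\[
\begin{array}{l|c|rrrrr|rrrrr}
 & & \alpha&\beta&\gamma&u&w&\kappa&K&r_0&r_1&r_2\\ \hline
\eqref{A} &+&1.5&1.5&-0.5&1.5&0.9&3&1.44&0.1317&0.268&0.0128\\
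 &-&1.5&-0.5&-1.1&-0.7&-0.5&-5&0.24&0.265&-0.08&0.1592\\ \hline
\eqref{B},\ q=\frac1{10} &+&1&1.5&-1.2&1.9&1&3.95&3.2&0.0533&0.9625&0.112\\
 &-&1&-1&-2&-1.1&-0.65&-6.05&1.6&0.1367&-0.1775&0.076\\ \hline
\eqref{B},\ q=\frac1{30} &+&1&1.5&-1.2&1.87&1.1&4.3167&3.0889&0.0092&0.2077&0.0967\\
 &-&1&-1&-2&-1.25&-0.9&-5.6833&1.4889&0.0139&-0.0305&0.0682
\end{array}
\]
In each case both rows have the same $\alpha$. In every row $K$, $r_0$ and $r_2$ are positive, while $\kappa$ and $r_1$ have the sign of the row. Hence every term in \eqref{eq:R} is non-negative if $S_1$ has that sign.

In case \eqref{A} also $c_6>0$. Then $R^\pm$ dominates the squares of $Q$, $S(S_2+wSS_1)$, $S_1^2$, $S^2S_1$ and $S^4$, up to a constant. Since $S_3$ is a linear combination of the first four, the last claim follows.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $u>0$ on $\T$ satisfy $|u_x|\le A$ and $\int u^{-1}dx\le B$, with $A,B>0$. Then $\min u\ge AL/(e^{AB}-1)$.
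\end{lemma}

\begin{proof}
With $\mu=\min u$ we have $B\ge\int_0^L(\mu+Ax)^{-1}dx=A^{-1}\log(1+AL/\mu)$.
\end{proof}

\begin{lemma}\label{lem:continuation}
Let $M,f\in C^\infty(0,\infty)$ with $M>0$, and let $h_0\in C^\infty(\T)$ be positive. The problem $h_t+(M(h)h_{xxx})_x=f(h)$, $h(0)=h_0$, has a unique smooth positive solution on a maximal interval $[0,T)$. If $T<\infty$, then
\[
\sup_{t<T}\bigl(\|h(t)\|_{W^1_\infty}+\|1/h(t)\|_\infty\bigr)=\infty .
\]
\end{lemma}

\begin{proof}
The equation is quasilinear and uniformly parabolic as long as $h$ stays in a compact subset of $(0,\infty)$. Local existence, uniqueness and smoothness are therefore classical, see \cite[Section 12]{Am}. Suppose that $T<\infty$ and that the supremum is finite. For $k\ge2$,
\[
\frac12\frac d{dt}\|\partial_x^kh\|_{L_2}^2=-\int\partial_x^{k+2}h\;\partial_x^{k-1}\bigl(M(h)h_{xxx}\bigr)dx+\int\partial_x^kh\;\partial_x^kf(h)\,dx .
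\]
Both $\partial_x^{k-1}(M(h)h_{xxx})-M(h)\partial_x^{k+2}h$ and $\partial_x^kf(h)$ are sums of bounded functions of $h$ times products $\prod_i\partial_x^{j_i}h_x$ with $\sum_ij_i\le k$. As $h_x$ is bounded, the Gagliardo--Nirenberg inequality bounds the $L_2$-norms of these products by $C\|h\|_{H^{k+1}}$. By interpolation,
\[
\frac d{dt}\|\partial_x^kh\|_{L_2}^2\le-c\|\partial_x^{k+2}h\|_{L_2}^2+C\|h\|_{H^{k+1}}^2\le C\bigl(1+\|\partial_x^kh\|_{L_2}^2\bigr).
\]
Thus all Sobolev norms stay bounded, and $h(t)$ has a smooth positive limit as $t\nearrow T$. The solution can then be continued beyond $T$, which is a contradiction.
\end{proof}

\bigskip
\noindent\textsc{MSC (2020):} 35K65, 35K25, 35B45, 35B65, 76A20.

\medskip
\noindent\textsc{Keywords:} thin-film equation, Navier slip, Lyapunov functional, gradient estimate, contact angle, positivity.

\end{document}
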